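# The center-of-gravity rate at the cost of the ellipsoid method

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a separation oracle for a convex set $K$ inside a ball of radius $R$ in $\mathbb R^n$, we find a point of $K$, or certify that $K$ contains no ball of radius $\varepsilon$, in $O(n\log(1+R^2/(n\varepsilon^2)))$ steps. Each step uses at most one oracle call and $O(n^2)$ arithmetic operations. The method is deterministic, uses only matrix–vector products and rank-one updates, and works with logarithmic word length. Its oracle complexity is optimal. Previously, cubic running time with logarithmic dependence on the accuracy was known only for randomized methods.

## 1. Introduction

Let $|\cdot|$ be the Euclidean norm and $B_R=\{z\in\mathbb R^n:|z|\le R\}$. A *separation oracle* for a convex set $K\subseteq B_R$ takes a point $x$ and either reports $x\in K$ or returns $g\ne0$ with $\langle g,z-x\rangle\le0$ for all $z\in K$. The *feasibility problem* is to find a point of $K$ or to report correctly that $K$ contains no ball of radius $\varepsilon$. Throughout, $0<\varepsilon\le R$, logarithms are natural, and
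$$\kappa=\frac{2nR}{\varepsilon},\qquad T_*=n\log\Big(1+\frac{R^2}{n\varepsilon^2}\Big).$$

The ellipsoid method spends $O(n^2)$ operations per oracle call but makes $O(n^2\log\kappa)$ calls. The center-of-gravity method [3] makes only $O(n\log\kappa)$ calls, but its steps are expensive. We show that a deterministic method can have both advantages.

### Previous results

The table gives orders of growth, with $\omega$ the matrix multiplication exponent. See [7] for a longer list.

| Method | Oracle calls | Other operations | Deterministic |
|---|---|---|---|
| Ellipsoid [2] | $n^2\log\kappa$ | $n^4\log\kappa$ | yes |
| Inscribed ellipsoid [4] | $n\log\kappa$ | $(n\log\kappa)^{4.5}$ | yes |
| Vaidya [5] | $n\log\kappa$ | $n^{\omega+1}\log\kappa$ | yes |
| Lee–Sidford–Wong [6] | $n\log\kappa$ | $n^3\log^{O(1)}\kappa$ | no |
| Jiang–Lee–Song–Wong [7] | $n\log\kappa$ | $n^3\log\kappa$ | no |
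| **This paper** | $T_*$ | $n^2T_*$ | **yes** |

The method of [7] relies on random sketching and fast rectangular matrix multiplication. To our knowledge, Vaidya's 1989 bound is still the best deterministic one. It is $n^4\log\kappa$ with ordinary matrix multiplication, and $n^{3.25+o(1)}\log\kappa$ with the recently announced bound $\omega\le9/4$ [10]. The same gap appears in the submodular minimization algorithm of Ene and Nguyen [8], which takes $\widetilde O(n^3)$ operations with randomization and $\widetilde O(n^{\omega+1})$ without.

At low accuracy, the subgradient method needs $O(R^2/\varepsilon^2)$ calls. Rodomanov and Nesterov [1] combine this rate with the ellipsoid rate in one method. The deterministic $O(R\sqrt n)$ regret bound of Gupta et al. [9] implies $O(\sqrt nR/\varepsilon)$ calls. Our $T_*$ is at most each of $R^2/\varepsilon^2$, $\sqrt nR/\varepsilon$ and $2n\log\kappa$.

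### Results

**Theorem 1.** There are absolute constants $c,C>0$ and a deterministic method with the following properties. Each step uses at most one oracle call, at most one square root, and $O(n^2)$ arithmetic operations. Let $x_t$ be the queries made in the first $k$ steps, and suppose they are answered by arbitrary nonzero vectors $g_t$.

**(a) Certificate.** Given $R$ and $\varepsilon$, after $k\ge CT_*$ steps the method holds multipliers $y_t\ge0$, not all zero, with
$$\max_{z\in B_R}\sum_t y_t\langle g_t,x_t-z\rangle<\varepsilon\sum_t y_t|g_t|. \tag{1}$$
In particular, it solves the feasibility problem with $O(T_*)$ calls and $O(n^2T_*)$ operations.

**(b) Volume.** Given only $R$, it ensures for every $k$ that
$$\operatorname{vol}\{z\in B_R:\langle g_t,z-x_t\rangle\le0\ \text{for all }t\}\le e^{Cn-ck}\operatorname{vol}B_R .$$

The method stores $O(n^2)$ numbers, plus one number per call if the multipliers are wanted.

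**Theorem 2.** Suppose the oracle returns unit vectors. The feasibility problem can be solved deterministically with $O(T_*)$ calls, $O(n^2T_*)$ operations on $O(\log\kappa)$-bit integers, and $O(n^2\log\kappa)$ bits of memory. Only $O(\log\kappa)$ bits of each coordinate of an answer are read.

Thus we obtain the running time of [7] without randomness or fast matrix multiplication, and with a sharper logarithm. For a set in the box $[-R,R]^n$, the setting of [7], $\log(nR/\varepsilon)$ becomes $\log(2R/\varepsilon)$. Section 6 shows that $T_*$ is optimal and gives applications. Our constants are large, and we make no claim about practical speed.

### Ideas and credit

The starting point is the subgradient ellipsoid method [1]. It queries the minimizer of a model with three parts: a Euclidean regularizer, a nonnegative linear combination of the cuts, and one rank-one quadratic per cut. A trace–determinant inequality then turns growth of the model's determinant into a lower bound on the total weight of a certificate. We use the same model and the same mechanism.

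In [1], each quadratic must be nonpositive on the remaining localization set. Each cut therefore stretches the metric by a factor of only $1+\Theta(1/n)$. We use a constant stretch and let the linear combination alone carry the proof of correctness. To make this work, we adjust the old multipliers after each cut and remove a quadratic when its multiplier becomes small.

Revoking metric updates is also the central idea of Gupta et al. [9] for regret minimization. Discarding cuts with small leverage score is due to Vaidya [5]. The new ingredients here are an exact identity for the multiplier update (Lemma 3) and a splitting rule, with its potential, that makes the two kinds of removal compatible.

## 2. The method

The only parameter is the unit of length, which we choose in Section 4. Put
$$\tau=2^{-18},\qquad m_0=8n/\tau^2 .$$
A *cut* is an affine function $z\mapsto\langle g_t,z-x_t\rangle$. The state consists of:

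- an affine function $\ell$, which is a nonnegative combination of cuts;
- a list of entries $(u_i,w_i)$, $i=1,\dots,m$, where $u_i$ is a positive multiple of a cut and $w_i\ge\frac12$ is its *weight*.

Initially $\ell=0$ and $m=0$. Write
$$a_i=\nabla u_i,\qquad H=I+\sum_i a_ia_i^{\top},\qquad \sigma_i=a_i^{\top}H^{-1}a_i .$$
We call $\sigma_i$ the *score* of entry $i$. We have $0<\sigma_i<1$. Since $1-1/s\le\log s$, we also have
$$\sum_i\sigma_i=n-\operatorname{tr}H^{-1}\le\min\{n,\log\det H\}. \tag{2}$$

The *current point* $x$ is the minimizer of
$$\tfrac12|z|^2+\ell(z)+\sum_i\big(u_i(z)+\tfrac12u_i(z)^2\big).$$
It satisfies
$$x+\nabla\ell+\sum_i(1+u_i(x))a_i=0,\qquad x=-H^{-1}\Big(\nabla\ell+\sum_i(1+u_i(0))a_i\Big). \tag{3}$$

A step performs the first of the following three operations that applies.

> **Prune**, if $m>m_0$. Choose $i$ with $\sigma_i\le\tau^2/4$. Add $w_iu_i$ to $\ell$ and delete entry $i$.
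>
> **Split**, if some $w_i\le0.51$. Delete entry $i$ and carry out one of the following options.
>
> - If $\sigma_i\le5\tau$, add $w_iu_i$ to $\ell$.
> - If $4N^2\tau\le\sigma_i\le20N^2\tau$ for some $N\in\{1,2,4,\dots\}$, add $(w_i-\frac12)u_i$ to $\ell$ and append $N$ copies of $(u_i/(2N),\,1)$.
>
> **Cut**, otherwise. Query $x$ and receive $g$. Take a positive multiple $a$ of $g$ with $\gamma:=a^{\top}H^{-1}a\in[\tau/5,\tau]$. Replace each $w_i$ by $w_i-a_i^{\top}H^{-1}a$. Then append $(u,1)$, where $u(z)=\langle a,z-x\rangle$.

Any permitted choice may be made. The slack in these rules is used in Section 5.

**The rules are well defined.** In Prune, (2) shows that the smallest score is below $\tau^2/8$. In Split, the intervals cover all possible scores, and $\sigma_i<1$ gives $N\le256$. In Cut, every weight starts above $0.51$ and changes by at most $\sqrt{\sigma_i\gamma}\le2^{-9}$, so it stays above $\frac12$. Finally, $m\le m_0+256=O(n)$ at all times.

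**Cost.** We maintain $H^{-1}$ and the scores. Each step replaces $H$ by $H+\theta aa^{\top}$ for a single vector $a$ and some $|\theta|\le1$. With $h=H^{-1}a$, the Sherman–Morrison formula gives
$$H^{-1}\leftarrow H^{-1}-\frac{\theta\,hh^{\top}}{1+\theta\langle a,h\rangle},\qquad
\sigma_j\leftarrow\sigma_j-\frac{\theta\langle a_j,h\rangle^2}{1+\theta\langle a,h\rangle}. \tag{4}$$
Scores of new entries are computed directly, and $x$ is computed from (3). A step therefore costs $O(n^2+mn)=O(n^2)$ operations.

## 3. Every step increases a potential

Define
$$L=\ell+\sum_iw_iu_i .$$
This is a nonnegative combination of cuts, $L(z)=\sum_ty_t\langle g_t,z-x_t\rangle$, and its coefficients $y_t$ will be the certificate. To recover them, store the coefficients of $\ell$ and, for each entry, its original cut and scale factor. Put $Y=\sum_ty_t|g_t|$. Then
$$|\nabla\ell|+\sum_iw_i|a_i|\le Y. \tag{5}$$
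Prune and Split do not change any $y_t$. The first step is a Cut, and $Y>0$ after every Cut. Hence $Y>0$ from the first step on.

Let
$$D=\min_z\Big\{\tfrac12|z|^2+L(z)\Big\},\qquad
P=\frac12\sum_i(w_i-1)^2,\qquad
G=\frac1{16}\sum_i\min\Big\{\frac{\sigma_i}{\tau},1\Big\}.$$
The potential is
$$\Phi=D-P+\log\det H+G-\frac{\tau}{20}\,m .$$
Initially $\Phi=0$. We write $\Delta$ for the change in one step.

**Lemma 3.** Let $u$ be any affine function, with gradient $a$, and let $\gamma=a^{\top}H^{-1}a$. Replace each $w_i$ by $w_i-a_i^{\top}H^{-1}a$ and append $(u,1)$. Then
$$\Delta(D-P)=u(x)-\gamma/2,$$
where $x$ is the current point before the change.

*Proof.* Put $h=H^{-1}a$, $d_i=\langle a_i,h\rangle$ and $p=\nabla L$. The equation $Hh=a$ gives
$$a-\sum_id_ia_i=h,\qquad |h|^2+\sum_id_i^2=\gamma .$$
The function $L$ changes by $u-\sum_id_iu_i$, so its gradient changes by $h$. Since
$$D=L(0)-\tfrac12|p|^2=L(x)-\langle p,x\rangle-\tfrac12|p|^2,$$
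we get
$$\Delta D=u(x)-\sum_id_iu_i(x)-\langle h,x+p\rangle-\tfrac12|h|^2 .$$
The new entry contributes nothing to $P$, so
$$\Delta P=-\sum_id_i(w_i-1)+\tfrac12\sum_id_i^2 .$$
Subtracting,
$$\Delta(D-P)=u(x)-\frac\gamma2-\Big\langle h,\;x+p+\sum_i(1+u_i(x)-w_i)a_i\Big\rangle .$$
As $p=\nabla\ell+\sum_iw_ia_i$, the inner product vanishes by (3). ∎

**Lemma 4.** Every step increases $\Phi$ by at least $\tau/32$.

*Proof.* **Cut.** Here $u(x)=0$, so $\Delta(D-P)=-\gamma/2$. Also $\Delta\log\det H=\log(1+\gamma)$.

We claim that $\Delta G\ge0$. Since $H$ increases, no old score increases, while the sum of all scores, $n-\operatorname{tr}H^{-1}$, increases. So the total decrease of the old scores is at most the new score $\sigma=\gamma/(1+\gamma)$. The old entries therefore lose at most $\sigma/(16\tau)$ in $G$. The new entry contributes exactly this amount, because $\sigma\le\tau$. This proves the claim, and
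$$\Delta\Phi\ge\log(1+\gamma)-\frac\gamma2-\frac\tau{20}\ge0.49\gamma-\frac{\tau}{20}\ge0.048\,\tau .$$

In the other two operations $D$ is unchanged and $H$ decreases. So the scores of the untouched entries, and their contributions to $G$, do not decrease. Let $\sigma$ be the score of the deleted entry.

**Prune.** The term $P$ does not increase, and $m$ drops by one. Using $\log(1-\sigma)\ge-2\sigma$,
$$\Delta\Phi\ge\log(1-\sigma)-\frac{\sigma}{16\tau}+\frac\tau{20}
\ge-\frac{\tau^2}2-\frac\tau{64}+\frac\tau{20}\ge\frac\tau{32}.$$

**Split.** The term $P$ drops by at least $\frac12(0.49)^2>0.12$. The deleted entry contributed at most $1/16$ to $G$. In the first option, therefore,
$$\Delta\Phi\ge0.12-\tfrac1{16}+\log(1-5\tau)>0.05 .$$

In the second option, $H$ becomes $H-(1-\frac1{4N})a_ia_i^{\top}$. Its determinant is multiplied by
$$1-\sigma+\frac{\sigma}{4N}\ge(4N)^{-\sigma},$$
by the weighted arithmetic–geometric mean inequality. We have $\sigma\le\sqrt\sigma\le N\sqrt{20\tau}$ and $4N\le2^{10}$. So $\log\det H$ drops by at most
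$$N\sqrt{20}\cdot2^{-9}\cdot10\log2<0.061\,N .$$
Each copy has score at least $\sigma/(4N^2)\ge\tau$, so the copies add $N/16$ to $G$. Altogether,
$$\Delta\Phi\ge0.12-\frac1{16}+N\Big(\frac1{16}-0.061-\frac\tau{20}\Big)>0.05 .\qquad∎$$

## 4. Proof of Theorem 1

After $k$ steps, Lemma 4 gives $\Phi\ge k\tau/32$. We now bound $\Phi$ from above. Put $\Lambda=1+1/(16\tau)$. By (2), in every state
$$\Phi\le D+\Lambda\log\det H. \tag{6}$$

### Part (a)

Let $s_1,\dots,s_n$ be the singular values of the matrix with rows $a_i$, padded with zeros if necessary. The triangle inequality for the nuclear norm, (5) and $w_i\ge\frac12$ give
$$\sum_js_j\le\sum_i|a_i|\le2Y.$$
By concavity of the logarithm,
$$\log\det H=\sum_j\log(1+s_j^2)\le2\sum_j\log(1+s_j)\le2n\log(1+2Y/n). \tag{7}$$

Let $\rho=R/\varepsilon$ and $q_0=\sqrt{1+\rho^2/n}$, so that $T_*=2n\log q_0$. Choose the unit of length so that
$$q:=4\Lambda/\varepsilon\in[q_0/4,\;q_0].$$
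Rescaling changes neither $\rho$ nor the validity of (1).

With $v=\varepsilon Y/(2\Lambda n)$, we have $1+2Y/n=1+qv\le q_0e^{v}$. Thus (7) gives
$$\Lambda\log\det H\le\varepsilon Y+\Lambda T_* .$$
Next, the inequality $s/(1+s)\le\log(1+s)$ at $s=\rho^2/n$ gives $\rho^2/q_0^2\le T_*$. Hence
$$\tfrac12R^2=8\Lambda^2\rho^2/q^2\le128\Lambda^2T_* .$$
For $z\in B_R$ we have $D\le\frac12R^2+L(z)$. So (6) yields, in every state,
$$\Phi\le L(z)+\varepsilon Y+129\Lambda^2T_*\qquad\text{for all }z\in B_R. \tag{8}$$

Once $k\tau/32>129\Lambda^2T_*$, it follows that $-L(z)<\varepsilon Y$ on $B_R$. This is (1).

If $K$ contained a ball of radius $\varepsilon$ with center $z^*$, every answer of its separation oracle would satisfy $\langle g_t,x_t-z^*\rangle\ge\varepsilon|g_t|$. This contradicts (1). So either some query lies in $K$, or (1) proves that there is no such ball.

### Part (b)

Choose the unit of length so that $R=\sqrt n$. Then $\operatorname{vol}B_R\ge1$. Let $\Omega$ be the set in (b), and assume it is nonempty.

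For $z\in\Omega$, the values $\ell(z)$ and $u_i(z)$ are nonpositive. Therefore
$$\sum_i|u_i(z)|\le-2L(z)\le|z|^2-2D\le n-2D .$$
In particular, $s:=1-D/n\ge\frac12$. Since $\sum_j|z_j|\le n$ on $B_R$,
$$\sum_j|z_j|+\sum_i|u_i(z)|\le2ns\qquad\text{on }\Omega. \tag{9}$$

Consider the $n+m$ affine functions $z_1,\dots,z_n,u_1,\dots,u_m$. By the Cauchy–Binet formula, $\det H$ is the sum of the squared Jacobian determinants of their $n$-element subfamilies. There are $\binom{n+m}{n}=e^{O(n)}$ subfamilies, because $m=O(n)$. So one of them has Jacobian at least $e^{-O(n)}\sqrt{\det H}$ in absolute value.

By (9), this subfamily maps $\Omega$ into an $\ell_1$-ball of radius $2ns$, whose volume is $(4ns)^n/n!\le(4es)^n$. Hence
$$\operatorname{vol}\Omega\le e^{O(n)}s^n(\det H)^{-1/2}.$$
By (6), $\Lambda\log\det H\ge k\tau/32+n(s-1)$. Therefore
$$\operatorname{vol}\Omega\le e^{O(n)}\big(se^{-s/(2\Lambda)}\big)^n e^{-k\tau/(64\Lambda)} .$$
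Since $se^{-s/(2\Lambda)}\le2\Lambda$, part (b) follows. ∎

**Remark (the role of Split).** A simpler variant has the same oracle bound as in (a), with small constants. Take $\gamma=1/8$ and never prune. Whenever $w_i<\frac12$, add $w_iu_i$ to $\ell$ and delete the entry. Weights remain positive because $8^{-1/2}<\frac12$.

After $T$ cuts, of which $m$ survive, Lemma 3 gives $D\ge(T-m)/8-T/16$. Each survivor had $\gamma=1/8$ against a matrix containing all older survivors, so $\det H\ge(9/8)^m$. This comparison with the survivors comes from [9]. It follows that $T\le16D+17\log\det H$, and the proof of (a) applies.

However, the list is no longer bounded by $O(n)$, and the resulting time bound is $O(n^3\log^2\kappa)$. Pruning removes the extra logarithm but invalidates this accounting. Split and the term $G$ restore it, by controlling the loss when an entry with a large score is removed.

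## 5. Finite precision: proof of Theorem 2

Integer operations here include shifts and locating the leading bit.

Choose the unit of length as in part (a), with $\varepsilon/4$ in place of $\varepsilon$. This changes $T_*$ by a factor of at most 16, and the unit can be taken to be a power of two. Let $\delta=2^{-b}$ be the working precision. We write "poly" for a quantity bounded by $\kappa^{O(1)}$, with an absolute exponent independent of $b$ and of the step. Then $R$, $1/\varepsilon$ and $T_*$ are poly.

**Implementation.** Maintain a symmetric matrix $X\approx H^{-1}$, initially $I$, and approximate scores $\tilde\sigma_i$. Evaluate the formulas for the inverse, the scores, the query point and the weights with $X$ in place of $H^{-1}$, and round each result to a multiple of $\delta$.

Round each oracle answer in the same way. The rounded answer and the point actually queried define the cut. In Cut, scale it by a power of two. Store the functions $u_i$ and the vector $\nabla\ell$ exactly. Below, $H,\sigma_i,x,L,Y,\Phi$ denote the exact quantities determined by this state.

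Report "no ball" if a step cannot be executed or if the run exceeds a resource bound in the theorem. It suffices to show that neither happens when $K$ contains a ball of radius $\varepsilon$. Let $z^*$ be its center, and let $B'$ be the concentric ball of radius $\varepsilon/2$. We prove by induction that after $k$ steps:

1. All choices of $i,N,\gamma$ have obeyed the rules, all weights are at least $\frac12$, all cuts are nonpositive on $B'$, and $\Phi\ge k\tau/64$.
2. Both $\|X^{-1}-H\|$ and $\max_i|\tilde\sigma_i-a_i^{\top}Xa_i|$ are at most $k\cdot\mathrm{poly}\cdot\delta$.

**Claim 1 bounds all sizes.** It implies $L(z^*)\le-\varepsilon Y/2$. Inequality (8), with $\varepsilon/4$, then gives
$$k\tau/64\le\tfrac12L(z^*)+O(T_*).$$
Thus $k=O(T_*)$, and $|L(z^*)|$ and $Y$ are poly. By (5) and $|u_i(z^*)|\le2|L(z^*)|$, the vector $\nabla\ell$ and all coefficients of the $u_i$ are poly. So are $\|H\|$ and, by (3), $|x|$.

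Every entry satisfied $a_i^{\top}H^{-1}a_i\ge\tau/5$ for the matrix $H\succeq I$ in use just before its creation. Hence $|a_i|^2\ge\tau/5$, and the weights are poly by (5). Each $u_i$ is a rounded cut times a power of two, and this factor is bounded below by a constant. So all stored numbers have $O(b+\log\kappa)$ bits.

**Claim 1 persists.** Claim 2 and $H\succeq I$ give $\|X-H^{-1}\|\le\mathrm{poly}\cdot\delta$. So the computed scores, query point, weights and value of $\gamma$ have error at most $\mathrm{poly}\cdot\delta$.

The rules have constant slack: the smallest score in Prune is below $\tau^2/8$, consecutive intervals in Split overlap, and the endpoints of $[\tau/5,\tau]$ have ratio greater than 4. A permitted choice can therefore be made from the computed values. Prune and Split are then exact, and Lemma 4 applies to them.

In Cut, $|a|^2\le\tau\|H\|$ is poly, so $u(x)\ge-\mathrm{poly}\cdot\delta$. The new weights differ from those in Lemma 3 by $\mathrm{poly}\cdot\delta$. Between the two weight vectors, the derivatives
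$$\partial\Phi/\partial w_i=u_i(0)-\langle\nabla L,a_i\rangle-(w_i-1)$$
are poly. Hence $\Delta\Phi\ge\tau/32-\mathrm{poly}\cdot\delta$. The weights stay above $0.51-2^{-9}-\mathrm{poly}\cdot\delta$. Finally, the cut with the unrounded normal is at most $-\varepsilon/2$ on $B'$, and rounding the normal changes it there by $\mathrm{poly}\cdot\delta$. So claim 1 persists for small enough $\delta$.

**Claim 2 persists.** Before rounding, (4) produces exactly $(X^{-1}+\theta aa^{\top})^{-1}$. The update itself therefore leaves $X^{-1}-H$ unchanged. The eigenvalues of $X^{-1}+\theta aa^{\top}$ lie between $\frac12$ and poly, so rounding the new $X$ changes its inverse by $\mathrm{poly}\cdot\delta$. Likewise, before rounding, (4) gives the exact change of each $a_j^{\top}Xa_j$. Each step thus adds at most $\mathrm{poly}\cdot\delta$ to either error.

Every requirement on $\delta$ has the form $\mathrm{poly}\cdot\delta\le1$, so $b=O(\log\kappa)$ suffices. The run then stays within its resource bounds and finds a point of $K$ in $O(T_*)$ steps. ∎

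## 6. Optimality and applications

The lower bound is the classical bisection argument [12], applied to a suitable number of coordinates.

**Proposition 5.** If $R\ge4\varepsilon$, every deterministic algorithm for the feasibility problem needs $\Omega(T_*)$ oracle calls.

*Proof.* Put
$$\rho=R/\varepsilon,\qquad d=\min\{n,\lfloor\rho^2/16\rfloor\},\qquad j=\lfloor\log_2(\rho/\sqrt d)\rfloor-1\ge1.$$
The oracle maintains a box in the first $d$ coordinates, initially $[-2^{j+1}\varepsilon,2^{j+1}\varepsilon]^d$. At each query it bisects the next coordinate in cyclic order. It keeps the half away from the query and returns the corresponding vector $\pm e_i$.

After $dj$ queries the box has half-side $2\varepsilon$. Let $K$ be the ball of radius $\varepsilon$ around its center, padded with zeros. Then $K\subseteq B_R$, because $\sqrt d\,2^{j+1}\le\rho$. This set is consistent with all answers and contains no query. Treating the output as one more query, we see that at least $dj$ calls are needed.

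If $\rho^2<16n$, then $dj\ge\rho^2/32\ge T_*/32$. Otherwise $dj\ge\frac n3\log_2(\rho/\sqrt n)=\Omega(T_*)$. ∎

In the applications, $Q\subseteq B_R$ is a convex body with a separation oracle, and $0<\alpha\le1$. Queries outside $Q$ are answered by that oracle. Each step costs $O(n^2)$ operations apart from the oracles.

**Corollary 6 (convex minimization).** Let $f$ be continuous and convex on $Q$, with an oracle for values and subgradients. In
$$O\Big(n\log\frac2\alpha+\log\frac{\operatorname{vol}B_R}{\operatorname{vol}Q}\Big)$$
steps, one can deterministically find $x\in Q$ with $f(x)-\min_Qf\le\alpha(\max_Qf-\min_Qf)$. For a ball or a cube, this takes $O(n\log(2/\alpha))$ calls and $O(n^3\log(2/\alpha))$ operations.

*Proof.* Answer queries in $Q$ by subgradients, stopping if one is zero. Let $x^*$ be a minimizer and $Q_\alpha=x^*+\alpha(Q-x^*)$. By Theorem 1(b), after the stated number of steps the remaining volume is less than $\operatorname{vol}Q_\alpha=\alpha^n\operatorname{vol}Q$. So some $z\in Q_\alpha$ has $\langle g_t,z-x_t\rangle>0$ for some $t$.

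As $z\in Q$, this $g_t$ is a subgradient. Hence
$$f(x_t)<f(z)\le\min_Qf+\alpha(\max_Qf-\min_Qf).$$
Return the best feasible query. For a cube, use its circumscribed ball, whose volume is larger by a factor $e^{O(n)}$. ∎

**Corollary 7 (submodular minimization).** An integer-valued submodular function on $n$ elements, bounded in absolute value by $M\ge1$, can be minimized deterministically with $O(n^2\log(2M))$ evaluations and $O(n^3\log(2M))$ other operations.

*Proof.* We use the standard properties of the Lovász extension [13]. It is convex on $[0,1]^n$ and has the same minimum as the set function. Its value at any point is a convex combination of the function's values on a chain of $n+1$ sets, found by sorting. These values also give a subgradient.

Apply Corollary 6 with $\alpha=1/(4M)$. The best set in the chain of the returned point is within $\frac12$ of optimal, so by integrality it is optimal. ∎

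The earlier near-cubic bounds of [6, 7, 8] are randomized. The bound of [8] is strongly polynomial, which Corollary 7 is not.

**Corollary 8 (monotone variational inequalities).** Suppose $Q$ contains a ball of known radius $r$. Let $F:Q\to\mathbb R^n$ be monotone, with $\langle F(x),z-x\rangle\le V$ for all $x,z\in Q$. In
$$O\Big(n\log\Big(1+\frac{R^2}{n\alpha^2r^2}\Big)\Big)$$
steps, one can deterministically find $\hat x\in Q$ with $\langle F(z),\hat x-z\rangle\le\alpha V$ for all $z\in Q$.

*Proof.* We use the standard conversion of a certificate into a solution [11, 1]. Answer queries in $Q$ by $F(x_t)$. If this is zero, $x_t$ is an exact solution. Apply Theorem 1(a) with $\varepsilon=\alpha r/2$. Let $J=\{t:x_t\in Q\}$ and $S=\sum_{t\in J}y_t$, and let $\bar z$ be the center of the inner ball.

Since $\bar z+rg_t/|g_t|\in Q$, the quantity $\langle g_t,\bar z-x_t\rangle+r|g_t|$ is at most $V$ for $t\in J$ and at most $0$ otherwise. Summing with weights $y_t$ and using (1) gives $(r-\varepsilon)Y\le SV$. In particular $S>0$.

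Put $\hat x=S^{-1}\sum_{t\in J}y_tx_t$. For $z\in Q$, the terms of (1) with $t\notin J$ are nonnegative. So by monotonicity,
$$\langle F(z),\hat x-z\rangle\le\frac1S\sum_{t\in J}y_t\langle g_t,x_t-z\rangle\le\frac{\varepsilon Y}{S}\le\frac{\varepsilon V}{r-\varepsilon}\le\alpha V.\qquad∎$$

The ellipsoid-type methods of [11, 1] build their certificates by a backward pass through the run. Here the multipliers are read directly from the final state.

## References

1. A. Rodomanov and Yu. Nesterov. Subgradient ellipsoid method for nonsmooth convex problems. CORE Discussion Paper 2021/08; arXiv, June 2021.
2. D. Yudin and A. Nemirovski. Informational complexity and efficient methods for the solution of convex extremal problems, 1976. N. Shor. Cut-off method with space extension in convex programming problems. *Cybernetics* 13, 1977.
3. A. Levin. On an algorithm for the minimization of convex functions. *Soviet Math. Dokl.* 6, 1965. D. Newman. Location of the maximum on unimodal surfaces. *J. ACM* 12, 1965.
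4. S. Tarasov, L. Khachiyan and I. Erlikh. The method of inscribed ellipsoids. *Soviet Math. Dokl.* 37, 1988.
5. P. Vaidya. A new algorithm for minimizing convex functions over convex sets. FOCS 1989; *Math. Program.* 73, 1996.
6. Y. T. Lee, A. Sidford and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015; arXiv:1508.04874.
7. H. Jiang, Y. T. Lee, Z. Song and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. STOC 2020; arXiv:2004.04250.
8. A. Ene and H. L. Nguyen. A faster strongly polynomial time algorithm for submodular function minimization. arXiv:2610.25403, 2026.
9. A. Gupta, G. Guruganesh, H. Lin, V. Mirrokni, R. Paes Leme and D. P. Woodruff. Optimal and efficient online inverse optimization. arXiv:2610.08735, 2026.
10. OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.
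11. A. Nemirovski, S. Onn and U. Rothblum. Accuracy certificates for computational problems with convex structure. *Math. Oper. Res.* 35, 2010.
12. A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.
13. L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, Springer, 1983.
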